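\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thmcite}{Theorem A}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\J}{\mathcal J}
\newcommand{\A}{\mathcal A}
\newcommand{\vs}{\varsigma}

\title[Non uniqueness]{Non uniqueness for energy critical and subcritical waves in a $3$-d domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The defocusing quintic wave equation with Dirichlet condition is globally well posed in the energy space on smooth domains of $\R^3$. We construct a bounded domain, smooth except at one boundary point, on which it is ill posed: for a dense set of data there are two finite energy solutions, both satisfying the energy inequality. The same is done for every power $3<p\le5$. Hence the classical condition $p\le3$, which gives uniqueness in an arbitrary domain, is optimal. The proof averages the equation along a chain of shrinking cavities, through which an instability arrives from infinitely small scales in finite time.
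\end{abstract}
\maketitle

\section{Introduction}
Let $\Omega\subset\R^3$ be a bounded connected open set, $1<p\le5$, $f(u)=|u|^{p-1}u$ and $F(u)=|u|^{p+1}/(p+1)$. This paper concerns real solutions of
\begin{equation}\label{NLW}
(\partial_t^2-\Delta)u+f(u)=0\ \text{ in }(0,\infty)\times\Omega,\qquad u|_{\partial\Omega}=0,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1),
\end{equation}
whose energy is
$$
E(u)(t)=\int_\Omega\Bigl(\frac{|\nabla u|^2+|\partial_tu|^2}2+F(u)\Bigr)dx .
$$
A \emph{weak solution} is a distributional solution such that $(u,\partial_tu)$ is weakly continuous from $[0,\infty)$ to $H^1_0(\Omega)\times L^2(\Omega)$ and $E(u)(t)\le E(u)(0)$ for all $t\ge0$. Weak solutions exist for all data, whatever the domain \cite{Se,Li,Sa}. Lions \cite[Chapter 1]{Li} proved that they are unique when $p\le3$, again in any domain, and left larger powers open.

Progress beyond $p=3$ has come from dispersion. Well-posedness in the energy space holds in $\R^3$ for $p<5$ \cite{GV} and $p=5$ \cite{ShSt}, and the quintic equation was solved outside strictly convex obstacles in \cite{SmSo}. Burq, Lebeau and Planchon \cite{BLP} then reached $p=5$ in every \emph{smooth} domain; see \cite{BP,BSS,LL} for later developments. Their result leaves a basic question. Is the regularity of the boundary a requirement of the method, or does the equation need it? We show that the equation needs it, as soon as $p>3$.

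\begin{thm}\label{main}
Let $3<p\le5$. There is a bounded connected open set $\Omega\subset\R^3$, whose boundary is $C^\infty$ except at one point, with the following properties.
\begin{enumerate}
\item For a dense set of data in $H^1_0(\Omega)\times L^2(\Omega)$, problem \eqref{NLW} has two weak solutions which differ on $[0,T]$ for every $T>0$.
\item For no $T>0$ is there a choice of one weak solution for each datum which is continuous from $H^1_0(\Omega)\times L^2(\Omega)$ to $\mathcal D'((0,T)\times\Omega)$.
\end{enumerate}
\end{thm}

\begin{rem}
Together with Lions' theorem, this shows that for $1<p\le5$ weak solutions are unique in every bounded domain if and only if $p\le3$. By density, uniqueness fails for data of arbitrarily small energy, although the equation is defocusing and, for $p<5$, subcritical.
\end{rem}

\begin{rem}
The negative results we know for defocusing waves are of another nature. Loss of regularity and instability \cite{Le,IMM}, and blow-up \cite{CIP,SWZ}, concern supercritical powers. The non uniqueness in \cite{QZ} concerns singular solutions, for which the nonlinear term is defined by mollification. In the opposite direction, uniqueness criteria based on energy inequalities are given in \cite{MP,St}.
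\end{rem}

\begin{rem}
Our domain depends on $p$ and is not Lipschitz at its singular point, so the theorem does not locate the regularity threshold for the boundary. We do not know whether our solutions conserve their energy, and we do not treat $p>5$.
\end{rem}

\begin{rem}
Several ingredients are borrowed. Non uniqueness caused by instabilities at arbitrarily small scales is the scenario of \cite{JS,ABC} for fluids, and of \cite{Pa} for a dyadic model. The reduction to a resonant chain of oscillators is in the spirit of \cite{CKSTT}. Each link of our chain is a self-trapping dimer \cite{ELS}, and it pushes the next one through a Melnikov integral, as in \cite{Ar}. The effect of a small aperture goes back to Rayleigh \cite{Ra}, and the relative energy inequality is that of \cite{St}.
\end{rem}

From now on $3<p\le5$, and we fix $\sigma$ such that
\begin{equation}\label{sigma}
\frac3{2p}<\sigma<\frac12,\qquad\text{which implies}\qquad 1<\sigma(p-1)<2 .
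\end{equation}
This is possible exactly because $p>3$. A constant is called \emph{uniform} if it depends only on $p$ and $\sigma$. Points are written $x=(x',x_3)$, functions in $H^1_0$ are extended by zero, and $\langle\cdot,\cdot\rangle$ is the $L^2$ pairing. The symbol $\E$ denotes the mean over independent uniformly distributed angles $\theta_1,\theta_2,\dots$

\section{The domain}
The domain is a chain of almost similar cavities joined by thin necks. In the model cavity we need two modes which barely overlap, and no resonances. We use the following genericity result.

\begin{thmcite}[Privat--Sigalotti \cite{PS}]
Let $D\subset\R^2$ be a smooth bounded domain diffeomorphic to a disc. There are diffeomorphisms arbitrarily $C^3$-close to the identity which map $D$ onto a domain whose Dirichlet eigenvalues, repeated according to multiplicity, are linearly independent over $\mathbb Q$.
\end{thmcite}

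\subsection{The cavity}
For a cylinder $Q=D\times(0,h)$, let $(\lambda_\alpha^2,e_\alpha)_{\alpha\ge1}$ be the Dirichlet eigenvalues, in increasing order, and real normalized eigenfunctions. Put
$$
\Lambda=\frac{\lambda_2}{\lambda_1},\qquad \kappa=\int_Qe_1^2e_2^2\,(e_1^2+e_2^2)^{\frac{p-3}2}dx .
$$

\begin{lem}\label{cavity}
There are cylinders $Q$, with $\kappa>0$ arbitrarily small, such that:
\begin{enumerate}
\item the $\lambda_\alpha$ are linearly independent over $\mathbb Q$;
\item $\lambda_\alpha=\Lambda\lambda_\beta$ only when $(\alpha,\beta)=(2,1)$;
\item $|Q|$, $\lambda_2$, $1/\lambda_1$, $1/(\Lambda-1)$, $\|e_1\|_\infty$ and $\|e_2\|_\infty$ are uniformly bounded;
\item $e_\alpha=\sqrt{2/h}\,\varphi_\alpha(x')\sin(\pi x_3/h)$ for $\alpha=1,2$, with $0\in D$ and $\varphi_2(0)<0<\varphi_1(0)$.
\end{enumerate}
\end{lem}
\begin{proof}
Join two disjoint discs, of radii $1$ and $9/10$, by a thin channel to get a smooth simply connected domain $D$. Let $(\mu_i,\varphi_i)$ be its Dirichlet eigenpairs. As the channel shrinks, the first two converge, in $\R\times L^2$, to the ground states of the two discs. By Theorem A we may assume in addition that the $\mu_i$ are rationally independent.

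For $h\in(1,2)$ and $s=\pi^2/h^2$, the eigenvalues of $Q$ are the numbers $\mu_i+k^2s$, $k\geq1$, and the two lowest are $\mu_1+s$ and $\mu_2+s$. In any open set $\|e_\alpha\|_\infty\le C\lambda_\alpha^{3/2}$. This gives (3), and $\kappa\to0$ because the limits of $\varphi_1$ and $\varphi_2$ have disjoint supports. Also $\kappa>0$, since $\varphi_1$ does not vanish in $D$. A translation and a choice of signs give (4).

The points $-\mu_i/k^2$ are pairwise distinct. Hence the analytic functions $s\mapsto(\mu_i+k^2s)^{1/2}$, which have distinct branch points, are linearly independent. Comparing roots also shows that
$$
(\mu_i+k^2s)(\mu_1+s)=(\mu_2+s)(\mu_{i'}+k'^2s)
$$
holds identically in $s$ only for $(i,k)=(2,1)$ and $(i',k')=(1,1)$. So (1) and (2) hold for all $h$ outside a countable set.
\end{proof}

We only consider such cylinders. The numbers
$$
r=\Lambda^{1-\sigma(p-1)},\qquad \vartheta=\Lambda^{2\sigma-2}
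$$
stay in a uniform compact subset of $(0,1)$. With $m_\alpha=(2/\lambda_\alpha)^{1/2}e_\alpha$, the averaged potential energy of the first two modes is
$$
\Phi(I,J)=\E\int_QF\bigl(\sqrt I\,m_1\cos\theta_1+\sqrt J\,m_2\cos\theta_2\bigr)dx .
$$

\begin{lem}\label{Phi}
On $[0,2]^2$ the second derivatives of $\Phi$ are nonnegative, with a uniform bound and a uniform modulus of continuity, and $\Phi_{IJ}\le C\kappa$. On $[\vartheta/2,2]^2$ we have $\Phi_{II}\ge c$ and $\Phi_{IJ}\ge c\kappa$. The constants $c,C>0$ are uniform.
\end{lem}
\begin{proof}
Differentiate and integrate by parts in the angles:
$$
\Phi_{II}=\frac1{12}\int_Qm_1^4\,\E\bigl[F^{(4)}\sin^4\theta_1\bigr],\qquad
\Phi_{IJ}=\frac14\int_Qm_1^2m_2^2\,\E\bigl[F^{(4)}\sin^2\theta_1\sin^2\theta_2\bigr],
$$
and similarly for $\Phi_{JJ}$. Here $F^{(4)}(v)=p(p-1)(p-2)|v|^{p-3}$ is continuous. By homogeneity and compactness, each of these means is comparable to $(Im_1^2+Jm_2^2)^{(p-3)/2}$. Now use Lemma \ref{cavity}(3), and the bound $\int|e_1|^{p+1}\ge c$ given by H\"older's inequality.
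\end{proof}

\subsection{The chain}
The construction depends on $Q$ and on two parameters $\mathsf d>0$ and $\delta\in\R$, which will be fixed in Section \ref{sign}.

Let $Q^{(n)}$, $n\ge0$, be smooth domains increasing to $Q$, all containing a fixed cylinder $\{|x'|<\rho_0\}\times(0,h)$. The spectrum of $Q$ is simple. Therefore the eigenvalues of $Q^{(n)}$ converge to those of $Q$, and so do the eigenfunctions, with suitable signs, in $H^1_0(Q)$. By odd reflection, the convergence is smooth near the two ends of the axis.

The model neck is a smooth domain
$$
\mathcal N=\{|x_3|>1\}\cup\{|x_3|\le1,\ |x'|<\varrho(x_3)\},
$$
where $\varrho$ is even and $\frac12\le\varrho\le1=\varrho(\pm1)$. Its \emph{mouths} are the discs $\{|x'|<1,\ x_3=\pm1\}$.

To a length $\ell_n$ we attach an amplitude, an energy, an action and a rate:
$$
A_n=\ell_n^{-\sigma},\qquad E_n=A_n^2\ell_n,\qquad \A_n=A_n^2\ell_n^2,\qquad \gamma_n=A_n^{p-1}\ell_n .
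$$
We also set $\epsilon_n=\gamma_n\ell_n$ and $d_n=\ell_n(\mathsf d\,\epsilon_n)^{1/3}$. The $n$-th cavity is
$$
Q_n=\ell_nQ^{(n)}+(0,0,y_n),\qquad y_n=y_{n-1}+h\ell_{n-1}+2d_n,\qquad y_0=0 .
$$
Its eigenvalues and normalized eigenfunctions are denoted by $\omega_{\alpha,n}^2$ and $e_{\alpha,n}$. We join $Q_{n-1}$ to $Q_n$ by the copy of $\mathcal N\cap\{|x_3|\le1\}$ dilated by $d_n$ and centered at $(0,0,y_n-d_n)$. The lengths are defined recursively by the tuning condition
\begin{equation}\label{tuning}
\omega_{1,n}=\omega_{2,n-1}-\delta\gamma_{n-1}.
\end{equation}
If $Q^{(0)}$ is close to $Q$ and $\ell_0$ is small, then $\ell_{n-1}/\ell_n$ stays close to $\Lambda$ and converges to it, and all the necks fit into the flat faces.

Let $\Omega$ be the union of the cavities and the necks. It is bounded and connected, and its boundary is smooth except at $x_\infty=(0,0,\lim y_n)$. By \eqref{sigma},
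\begin{equation}\label{rates}
E_n\text{ and }\epsilon_n\text{ decrease geometrically},\qquad \gamma_n\text{ and }\gamma_nE_n^{1/2}=A_n^p\ell_n^{3/2}\text{ increase geometrically}.
\end{equation}
Moreover $\gamma_{n-1}/\gamma_n\to r$ and $\A_{n+1}/\A_n\to\vartheta$. In the rest of this section, and in Sections \ref{apriori} and \ref{limit}, constants may depend on $\Omega$.

\subsection{Quasimodes}
\begin{prop}\label{quasi}
For each $\alpha$ and all large $n$ there is a real function $\tilde e_{\alpha,n}\in H^1_0(\Omega)$, supported in $Q_{n-1}$, $Q_n$, $Q_{n+1}$ and the two necks between them, with the following properties. The function $R_{\alpha,n}=(-\Delta-\omega_{\alpha,n}^2)\tilde e_{\alpha,n}$ is in $L^2(\Omega)$, it vanishes in the necks, and
\begin{equation}\label{qbounds}
\|\nabla(\tilde e_{\alpha,n}-e_{\alpha,n})\|_2=o(\ell_n^{-1}),\qquad \|\tilde e_{\alpha,n}\|_\infty\le C_\alpha\ell_n^{-3/2},\qquad \|R_{\alpha,n}\|_2\le C_\alpha\frac{\gamma_n}{\ell_n}.
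\end{equation}
As $n\to\infty$,
\begin{equation}\label{qlimits}
\frac{\langle R_{\alpha,n},e_{\alpha,n}\rangle}{2\omega_{\alpha,n}\gamma_n}\to s_\alpha,\qquad
\frac{\langle R_{1,n},e_{2,n-1}\rangle}{2\omega_{1,n}\gamma_n}\to\J,\qquad
\frac{\langle R_{2,n-1},e_{1,n}\rangle}{2\omega_{1,n}\gamma_n}\to\J .
\end{equation}
The real numbers $s_\alpha$ do not depend on $\delta$, and $\J=c_Q\,\mathsf d$, where $c_Q>0$ does not depend on $\mathsf d$ or $\delta$.
\end{prop}
\begin{proof}
Rescale so that $\ell_n=1$, and write $e=e_{\alpha,n}$ and $\omega=\omega_{\alpha,n}$. Let $e^\flat$ be the inward normal derivative of $e$. In $\Omega$, the distribution $(-\Delta-\omega^2)e$ is the measure $-e^\flat dS$ carried by the two mouths of $Q_n$. We correct it separately at each of them.

Let $M$ be such a mouth and $d$ its radius, so that $d^3$ is comparable to $\epsilon_n$. Let $M'$ be the opposite mouth of the same neck. Let $B$ be a ball with the same center as the neck, whose radius is small and depends only on $\alpha$. Then $\Omega\cap B$ consists of the neck and two caps, and $2\omega^2$ is below the first Dirichlet eigenvalue of $B$. Hence there is a unique $\psi\in H^1_0(\Omega\cap B)$ with
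$$
(-\Delta-\omega^2)\psi=e^\flat dS|_M .
$$
The trace inequality $\|\psi\|_{L^4(\text{plane})}\le C\|\nabla\psi\|_2$ gives $\int_{M\cup M'}|\psi|\le Cd^{3/2}\|\nabla\psi\|_2$. Therefore
\begin{equation}\label{psi}
\|\nabla\psi\|_2\le Cd^{3/2},\qquad \int_{M\cup M'}|\psi|\le Cd^3 .
\end{equation}
Also $|\psi|$ is dominated by the Newtonian potential of $|e^\flat|dS+\omega^2|\psi|$, so $\|\psi\|_\infty\le Cd$.

In each cap, $\psi$ solves the Helmholtz equation and its boundary values are carried by a mouth. Write $\psi=\psi_1+\psi_2$ there, where $\psi_1$ is the half-space double layer potential, for the Helmholtz operator, with these boundary values. By \eqref{psi}, $\psi_1=O(d^3)$ in $C^1$ outside $\frac14B$. So the boundary values of $\psi_2$ have an extension which is $O(d^3)$ in $H^1$, and $\|\psi_2\|_{H^1}=O(d^3)$ by coercivity.

Take $\chi\in C_c^\infty(B)$ equal to $1$ on $\frac12B$. Define $\tilde e$ by adding to $e$ the two correctors $\chi\psi$. Then $R$ is the sum of the two commutators $-[\Delta,\chi]\psi$, and \eqref{qbounds} follows.

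Next let $e'$ be an eigenfunction, of frequency $\omega'$, of a cavity adjacent to the neck, and let $M''\in\{M,M'\}$ be the mouth of this cavity. By Green's formula, the corrector contributes to $\langle R,e'\rangle$ the amount
\begin{equation}\label{green}
-\int_{M''}\psi\,e'^\flat\,dS+(\omega'^2-\omega^2)\int\chi\psi\,e' .
\end{equation}
In the cases \eqref{qlimits} we have $\omega'-\omega=O(d^3)$ by \eqref{tuning}, so the last term is $o(d^3)$.

Place the origin at the center of the neck. By \eqref{psi}, the functions $d^{-1}\psi(d\,\cdot)$ are bounded in $\dot H^1_0(\mathcal N)$. They converge weakly to $e^\flat_0\Psi$, where $e_0^\flat$ is the limit of $e^\flat$ at the center of $M$, and $\Psi\in\dot H^1_0(\mathcal N)$ solves $-\Delta\Psi=dS$ on the corresponding mouth of $\mathcal N$. By the strong maximum principle $\Psi>0$. Thus \eqref{green} equals
$$
-c\,d^3e_0^\flat e_0'^\flat+o(d^3),
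$$
where $c>0$ is the integral of $\Psi$ over one of the mouths. Since $\mathcal N$ is symmetric, the constant $c$ is the same for the last two limits in \eqref{qlimits}. For these, $e_0^\flat e_0'^\flat<0$ by Lemma \ref{cavity}(4). The definition of $d_n$ now gives \eqref{qlimits}.
\end{proof}

\section{Non uniqueness}
Here is the plan. By \eqref{tuning}, the first mode of $Q_n$ and the second mode of $Q_{n-1}$ exchange energy on the time scale $1/\gamma_n$; we call them the \emph{$n$-th pair}. We put every pair at an unstable equilibrium, which it can leave in two opposite directions. When pair $n+1$ leaves, it shifts a frequency in $Q_n$ by an amount of order $\kappa\gamma_n$, and this decides the direction in which pair $n$ leaves. Since $\sum1/\gamma_n<\infty$, a choice of direction made at $n=\infty$ reaches any given pair in finite time.

Fix $n_1$ large enough for Proposition \ref{quasi} to apply when $\alpha\le2$ and $n\ge n_1-1$. Given complex numbers $\mathsf a_n,\mathsf b_{n-1}$, $n\ge n_1$, with $|\mathsf a_n|^2+|\mathsf b_{n-1}|^2=2$, put
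$$
U_n(t)=\sqrt{2\A_n}\,\operatorname{Re}\Bigl(\frac{\mathsf a_ne^{-i\omega_{1,n}t}}{\sqrt{\omega_{1,n}}}\,\tilde e_{1,n}+\frac{\mathsf b_{n-1}e^{-i\omega_{2,n-1}t}}{\sqrt{\omega_{2,n-1}}}\,\tilde e_{2,n-1}\Bigr).
$$
The norm of $(U_n,\partial_tU_n)$ in $H^1_0\times L^2$ is $O(E_n^{1/2})$. The data
$$
(u_0,u_1)=\sum_{n\ge n_1}(U_n,\partial_tU_n)(0)
$$
are called \emph{admissible}. We say that pair $n$ is \emph{at rest} if $\mathsf a_n=\mathsf b_{n-1}=1$.

\subsection{An a priori estimate}\label{apriori}
We must first make sure that the large cavities, which carry most of the energy, do not flood the small ones.

\begin{prop}\label{bound}
There are $c,C>0$ with the following property. If $u$ is a weak solution with admissible data and $m\ge n_1$, then $w=u-\sum_{n_1\le n<m}U_n$ satisfies
$$
\|\nabla w(t)\|_2^2+\|\partial_tw(t)\|_2^2\le CE_m\qquad\text{for }0\le t\le c/\gamma_m .
$$
\end{prop}
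\begin{proof}
Let $U=u-w$, $G=(\partial_t^2-\Delta)U+f(U)$, and
$$
\mathcal E=\int_\Omega\Bigl(\frac{|\nabla w|^2+|\partial_tw|^2}2+F(u)-F(U)-f(U)w\Bigr)dx .
$$
By convexity, $\mathcal E$ controls the quantity to be estimated. We have
$$
\mathcal E=E(u)-E(U)-\int\bigl(\nabla U\cdot\nabla w+\partial_tU\,\partial_tw+f(U)w\bigr).
$$
The last two terms can be differentiated in time, by testing \eqref{NLW} against $\partial_tU$. The energy inequality then gives
\begin{equation}\label{relative}
\mathcal E(t)\le\mathcal E(0)+\int_0^t\!\!\int_\Omega\Bigl(|G\,\partial_tw|+C|\partial_tU|\bigl(|U|^{p-2}w^2+|w|^p\bigr)\Bigr).
\end{equation}
The supports of the $U_n$ have measure $O(\ell_n^3)$ and bounded overlap. Moreover $|U_n|+\ell_n|\partial_tU_n|\le CA_n$. From \eqref{qbounds} and \eqref{rates} we get
$$
\|G\|_2\le C\gamma_mE_m^{1/2},\qquad \bigl\||\partial_tU||U|^{p-2}\bigr\|_{3/2}\le C\gamma_m,\qquad \|\partial_tU\|_{\frac6{6-p}}\le C\gamma_mE_m^{1-\frac p2}.
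$$
Indeed each norm is bounded by a geometric sum dominated by its last term. Similarly $\||U|^{p-1}\|_{3/2}\le C\sum\epsilon_n\le C$, whence $\mathcal E(0)\le CE_m$.

Using $\|w\|_6\le C\|\nabla w\|_2$ in \eqref{relative}, we find that $y=\mathcal E/E_m$ satisfies
$$
y(t)\le C+C\gamma_m\int_0^t\bigl(y^{1/2}+y+y^{p/2}\bigr).
$$
Hence $y$ is bounded for $\gamma_mt\le c$.
\end{proof}

\subsection{The limit system}\label{limit}
For a weak solution $u$, define
$$
z_{\alpha,n}(t)=\Bigl(\frac{\omega_{\alpha,n}}{2\A_n}\Bigr)^{1/2}e^{i\omega_{\alpha,n}t}\Bigl\langle u+\frac{i\,\partial_tu}{\omega_{\alpha,n}},\tilde e_{\alpha,n}\Bigr\rangle .
$$
Equation \eqref{NLW} gives
\begin{equation}\label{zdot}
i\dot z_{\alpha,n}=\frac{e^{i\omega_{\alpha,n}t}}{(2\omega_{\alpha,n}\A_n)^{1/2}}\Bigl(\langle f(u),\tilde e_{\alpha,n}\rangle+\langle u,R_{\alpha,n}\rangle\Bigr).
\end{equation}
The amplitudes of the pairs are
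$$
a_n=z_{1,n},\qquad b_n=(\A_n/\A_{n+1})^{1/2}e^{-i\delta\gamma_nt}z_{2,n}.
$$
For admissible data, \eqref{qbounds} shows that, as $n\to\infty$ and uniformly in the data,
\begin{equation}\label{initial}
a_n(0)=\mathsf a_n+o(1),\qquad b_n(0)=\mathsf b_n+o(1),\qquad z_{\alpha,n}(0)=o(1)\quad(\alpha\ge3).
\end{equation}

\begin{prop}\label{averaging}
Let $T>0$. Let $n\to\infty$ along a sequence, and for each such $n$ take a weak solution with admissible data. Along a subsequence, for every $j\in\mathbb Z$, the functions $\tau\mapsto(a_{n+j},b_{n+j})(\tau/\gamma_n)$ converge uniformly on $[0,T]$. Their limits, written $(a_j,b_j)$, satisfy $|a_j|^2+|b_{j-1}|^2=2$ and
\begin{equation}\label{system}
\begin{aligned}
ir^j\dot a_j&=\bigl(\Phi_I(|a_j|^2,\vartheta|b_j|^2)+s_1\bigr)a_j+\J b_{j-1},\\
ir^j\dot b_{j-1}&=r\bigl(\Phi_J(|a_{j-1}|^2,\vartheta|b_{j-1}|^2)+s_2+\delta\bigr)b_{j-1}+\J a_j .
\end{aligned}
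\end{equation}
\end{prop}
\begin{proof}
\emph{Compactness.} Fix $j$ and put $k=n+j$. Apply Proposition \ref{bound} with $m=n-j_0$. Here $j_0$ is fixed and so large that $c/\gamma_m\ge T/\gamma_n$, and that $u=w$ in $Q_{k-1}$ and beyond. In this region, for $t\le T/\gamma_n$,
$$
\|\nabla u\|_2+\|u\|_6+\|\partial_tu\|_2\le CE_k^{1/2}.
$$
With \eqref{qbounds} and \eqref{zdot} this gives $|z_{\alpha,k}|+\gamma_n^{-1}|\dot z_{\alpha,k}|\le C_\alpha$. By a diagonal argument, all the functions $z_{\alpha,n+j}(\tau/\gamma_n)$ converge uniformly, to limits $z_{\alpha,j}(\tau)$.

\emph{Reduction to finitely many modes.} Let $v(t,y)=A_k^{-1}u(t,(0,0,y_k)+\ell_ky)$ for $y\in Q^{(k)}$. It is bounded in $H^1\cap L^6$. Cut it off near the two mouths, at the scale of their radii. The gradient of the cutoff is bounded in $L^3$, so the resulting function $v^\circ$ is bounded in $H^1_0(Q)$. Moreover $v-v^\circ\to0$ in $L^p$, since $p<6$. For each $\beta$, uniformly in time,
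$$
\langle v^\circ,e_\beta\rangle=(2/\lambda_\beta)^{1/2}\operatorname{Re}\bigl(z_{\beta,k}e^{-i\omega_{\beta,k}t}\bigr)+o(1).
$$
The analogous formula for $\partial_tv$ and Bessel's inequality give $\sum_\beta\lambda_\beta|z_{\beta,j}|^2\le C$. Hence
$$
v_\theta=\sum_\beta(2/\lambda_\beta)^{1/2}\operatorname{Re}\bigl(z_{\beta,j}e^{-i\theta_\beta}\bigr)e_\beta
$$
is bounded in $H^1_0(Q)$.

The embedding $H^1_0(Q)\subset L^p(Q)$ is compact. So the part of $v^\circ$, or of $v_\theta$, carried by the modes $\beta>M$ tends to zero in $L^p$ as $M\to\infty$, uniformly. The same holds in the two neighbouring cavities. In the nonlinear term of \eqref{zdot} we may replace $\tilde e_{\alpha,k}$ by $e_{\alpha,k}$, by \eqref{qbounds} and because $6/(6-p)\le6$. Thus, up to an error $\gamma_n(o_{n\to\infty}(1)+o_{M\to\infty}(1))$, the right side of \eqref{zdot} may be computed with the first $M$ modes of each cavity.

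\emph{Averaging.} We have $\ell_k\omega_{\beta,k}\to\lambda_\beta$ and $\gamma_n\ell_k\to0$. By Lemma \ref{cavity}(1) and Weyl's criterion, the phases $(\omega_{\beta,k}\tau/\gamma_n)_{\beta\le M}$ become equidistributed on the torus over every interval of values of $\tau$. This determines the limit of the nonlinear term.

The linear term is a finite sum of oscillations, with frequencies $\omega_{\alpha,k}\pm\omega_{\beta,k'}$, $|k'-k|\le1$, and with coefficients $O(\gamma_n)$ which vary on the scale $1/\gamma_n$. By Lemma \ref{cavity}(1) and (2), all of them average to zero except those listed in \eqref{qlimits}.

Integrate in time, let $n\to\infty$ and then $M\to\infty$. For $\alpha\ge3$ we obtain
\begin{equation}\label{inactive}
ir^j\dot z_{\alpha,j}=(2\lambda_\alpha)^{-1/2}\,\E\Bigl[e^{i\theta_\alpha}\int_Qf(v_\theta)e_\alpha\Bigr]+s_\alpha z_{\alpha,j}.
\end{equation}
For $\alpha=1,2$ we obtain the same equation, with in addition the exchange term inside the pair. Multiply \eqref{inactive} by $\bar z_{\alpha,j}$ and take imaginary parts. The right side gives
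$$
-\frac12\,\E\Bigl[\partial_{\theta_\alpha}\int_QF(v_\theta)\Bigr]=0 .
$$
So $|z_{\alpha,j}|$ is constant, and $z_{\alpha,j}=0$ for $\alpha\ge3$ by \eqref{initial}.

Only two modes remain in $v_\theta$, and $|z_{2,j}|^2=\vartheta|b_j|^2$. The nonlinear terms therefore reduce to $\Phi_Iz_{1,j}$ and $\Phi_Jz_{2,j}$. Taking \eqref{tuning} and \eqref{qlimits} into account, we get \eqref{system}. This system conserves $|a_j|^2+|b_{j-1}|^2$, whose initial value is $2$.
\end{proof}

\subsection{Transmission of a sign}\label{sign}
In this section all constants are uniform. Put
$$
g(Z)=\Phi_I(1+Z,\vartheta)-\Phi_I(1,\vartheta)-r\bigl(\Phi_J(1,\vartheta(1-Z))-\Phi_J(1,\vartheta)\bigr).
$$
By Lemma \ref{Phi}, $g'\ge c_0>0$ on $[-\frac12,\frac12]$, and $g'$ has a uniform bound and a uniform modulus of continuity. Given $Q$, we choose $\mathsf d$ and then $\delta$ so that
$$
\J=\frac{c_0}{64},\qquad \Phi_I(1,\vartheta)+s_1=r\bigl(\Phi_J(1,\vartheta)+s_2+\delta\bigr).
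$$
For a solution of \eqref{system}, set
$$
Y_j=(Z_j,\phi_j),\qquad Z_j=|a_j|^2-1=1-|b_{j-1}|^2,\qquad \phi_j=\arg(b_{j-1}\bar a_j).
$$
We always have $|Z_j|\le1$. As long as $|Z_j|\le\frac12$, the system \eqref{system} gives
\begin{equation}\label{pendulum}
r^j\dot Y_j=V(Y_j)-\kappa\bigl(k_j^+Z_{j+1}+k_j^-Z_{j-1}\bigr)(0,1).
\end{equation}
Here $V=(-\partial_\phi H,\partial_ZH)$ is the Hamiltonian field of
$$
H(Z,\phi)=\int_0^Zg+2\J\bigl(\sqrt{1-Z^2}\cos\phi-1\bigr),
$$
and
$$
k_j^+=\frac\vartheta\kappa\int_0^1\Phi_{IJ}\bigl(1+Z_j,\vartheta(1-sZ_{j+1})\bigr)ds,\qquad
k_j^-=\frac r\kappa\int_0^1\Phi_{IJ}\bigl(1+sZ_{j-1},\vartheta(1-Z_j)\bigr)ds .
$$
By Lemma \ref{Phi}, $c\le k_j^+\le C$ and $0\le k_j^-\le C$.

The origin is a saddle of $V$, with exponent $\mu=(2\J(g'(0)-2\J))^{1/2}$. With $\beta=2\J/\mu$, the unstable and stable coordinates are
$$
X=Z+\beta\phi,\qquad X'=Z-\beta\phi .
$$
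We use the norm $|Y|=\max(|X|,|X'|)\ge|Z|$. In these coordinates $V(Y)=(\mu X,-\mu X')+o(|Y|)$, and the quadratic part of $H$ is a positive multiple of $XX'$. The last term of \eqref{pendulum} has norm at most $C_1\kappa(|Z_{j+1}|+|Z_{j-1}|)$.

Let $\mu'=\sqrt r\,\mu$, and fix $\nu>0$ such that
$$
\mu'+2\nu\le\mu\le\mu'/r-2\nu .
$$
Then fix $\eta_0>0$ so small that the following hold for $|Y|\le\eta_0$:
\begin{itemize}
\item the nonlinear part of $V$ has norm at most $\frac\nu2|Y|$;
\item $|Z|\le\frac12$ and $\sqrt{1-Z^2}\cos\phi\ge\frac34$;
\item $|X'|\le\frac12|X|$ on the local unstable manifold;
\item $|\partial_{X'}H|\ge c|X|$ wherever $|X'|\le|X|$.
\end{itemize}
For $\eta<\eta_0/2$ and $\vs=\pm1$, let $P_\vs$ be the point of the local unstable manifold where $X=\vs\eta$. Let $Y^\vs=(Z^\vs,\phi^\vs)$ be the orbit of $V$ starting from $P_\vs$.

This orbit lies in $\{H=0\}$. There $c_0Z^2/2\le4\J$, so that $Z^2\le\frac18$. Moreover, $H=Z=0$ only at the saddle, modulo $2\pi$ in $\phi$. Consequently
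\begin{equation}\label{onesign}
0<\vs Z^\vs(s)\le8^{-1/2}\qquad\text{for all }s\ge0 .
\end{equation}

\begin{prop}\label{domino}
There is $\eta>0$ such that, for all sufficiently small $\kappa$, the following holds for some $T_0=T_0(\kappa)$. Consider a solution of \eqref{system} on $[0,\tau_1+T_0]$ such that $|a_j|^2+|b_{j-1}|^2=2$ for all $j$, and $Y_j(0)=0$ for $j\le0$. Assume that
$$
|Y_1(\tau_1)-P_\vs|\le\sqrt\kappa,\qquad |Y_1(\tau)|\le2\eta\,e^{-\mu'(\tau_1-\tau)/r}\quad(0\le\tau\le\tau_1).
$$
Then there is $\tau_0\in[\tau_1,\tau_1+T_0]$ such that $|Y_0(\tau_0)-P_{-\vs}|\le\frac12\sqrt\kappa$ and
$$
|Y_0(\tau)|\le\eta\,e^{-\mu'(\tau_0-\tau)},\qquad \vs X_0(\tau)\le\frac\eta4\qquad(0\le\tau\le\tau_0).
$$
\end{prop}
\begin{proof}
We shall choose $\eta$, then a time $L$, and finally $\kappa$. The symbol $o$ refers to $\kappa\to0$ with $\eta$ and $L$ fixed.

\emph{Before $\tau_1$.} Let $S=\sup_{j\le0}|Y_j|$. Since $r^{-j}\le1$ for $j\le0$, equation \eqref{pendulum} gives, for small $\kappa$ and as long as $S\le\eta_0$,
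$$
S(\tau)\le\int_0^\tau\bigl((\mu+\nu)S+C_1\kappa|Z_1|\bigr).
$$
Gronwall's lemma and a continuity argument yield, with $K=2C_1/\nu$,
\begin{equation}\label{early}
S(\tau)\le K\kappa\eta\,e^{-\mu'(\tau_1-\tau)/r}\quad(\tau\le\tau_1),\qquad S(\tau)\le C_L\kappa\quad(\tau\le\tau_1+L).
\end{equation}

\emph{The push.} On $[\tau_1,\tau_1+L]$, the neighbours act on pair $1$ by a force $O(\kappa)$, whatever they do. Hence $Y_1(\tau_1+s)=Y^\vs(s/r)+o(1)$. By \eqref{early}, on the same interval,
$$
\dot X_0=\mu X_0-\kappa\beta k_0^+Z_1+o(\kappa),\qquad \dot X_0'=-\mu X_0'+\kappa\beta k_0^+Z_1+o(\kappa).
$$
From the first equation, \eqref{onesign} and \eqref{early}, we get
$$
-\vs X_0(\tau_1+L)\ge\kappa e^{\mu L}\Bigl(c\int_0^Le^{-\mu s}|Z^\vs(s/r)|\,ds-K\eta-o(1)\Bigr).
$$
Until it reaches $\eta_0$, the quantity $|X|$ grows along $Y^\vs$ at a rate between $\mu-\nu$ and $\mu+\nu$, and $|Z|\ge|X|/4$. Since $(\mu-\nu)/r\ge\mu$, the integrand is at least $\eta/4$ for
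$$
s\le L_0:=\frac r{\mu+\nu}\log\frac{\eta_0}\eta .
$$
Fix $\eta$ so small that $cL_0/4\ge K+2$. For $L\ge L_0$ and small $\kappa$, we then have
$$
-\vs X_0(\tau_1+L)\ge\kappa\eta\,e^{\mu L}.
$$
The second equation gives $|X_0'(\tau_1+L)|\le C_2\kappa$, with $C_2$ independent of $L$. Fix $L\ge L_0$ such that $\eta e^{\mu L}\ge\max(2C_2,4C_1/\nu,1)$.

\emph{The fall.} After $\tau_1+L$ we use only $|Z_{\pm1}|\le1$. As long as
$$
|X_0'|\le|X_0|,\qquad 4C_1\kappa/\nu\le|X_0|\le\eta,
$$
equation \eqref{pendulum} gives $\frac d{d\tau}|X_0|\ge(\mu-\nu)|X_0|$. It also gives $\frac d{d\tau}|X_0'|<0$ whenever $|X_0'|=|X_0|$. So these conditions persist, and $X_0$ keeps its sign, until a time $\tau_0$ at which $X_0=-\vs\eta$. Moreover
\begin{equation}\label{late}
e^{(\mu-\nu)(\tau_0-\tau_1-L)}\le1/\kappa .
\end{equation}
We take $T_0=L+(\mu-\nu)^{-1}\log(1/\kappa)$.

The required bounds on $Y_0$ and $X_0$ hold on $[\tau_1+L,\tau_0]$, because $\mu-\nu>\mu'$. For $\tau\le\tau_1+L$, \eqref{early} and \eqref{late} give
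$$
|Y_0(\tau)|\le C_L'\,\kappa\,e^{-\mu'(\tau_1+L-\tau)}\le C_L'\,\kappa^{1-\mu'/(\mu-\nu)}e^{-\mu'(\tau_0-\tau)},
$$
which is enough for small $\kappa$.

Finally, $H(Y_0(\tau_1))=O(\kappa^2)$ and $\frac d{d\tau}H(Y_0)=O(\kappa)$. So $H(Y_0(\tau_0))=O(\kappa T_0)$. On the segment $\{X=-\vs\eta,\ |X'|\le\eta\}$ we have $|\partial_{X'}H|\ge c\eta$, and $H(P_{-\vs})=0$. Therefore $|Y_0(\tau_0)-P_{-\vs}|\le C\kappa T_0/\eta\le\frac12\sqrt\kappa$ for small $\kappa$.
\end{proof}

We now fix $Q$, with $\kappa$ so small that Proposition \ref{domino} applies and $\sqrt\kappa<\eta/2$. This completes the choice of $\Omega$. We set $T=T_0/(1-r)$.

\subsection{Two solutions}
For a weak solution of \eqref{NLW}, define again $Y_n=(|a_n|^2-1,\arg(b_{n-1}\bar a_n))$, and let $X_n$ be its unstable coordinate. We say that the solution has property $\mathcal P_n(\vs)$ if there is $t_n\in[0,T/\gamma_n]$ such that $|Y_n(t_n)-P_\vs|\le\sqrt\kappa$ and, for $0\le t\le t_n$,
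$$
\operatorname{Re}(b_{n-1}\bar a_n)\ge\frac12,\qquad |Y_n(t)|\le2\eta\,e^{-\mu'\gamma_n(t_n-t)},\qquad \vs X_n(t)\ge-\frac\eta2 .
$$
This property is stable under uniform convergence of $(a_n,b_{n-1})$ on $[0,T/\gamma_n]$.

The properties $\mathcal P_n(1)$ and $\mathcal P_n(-1)$ exclude each other. Indeed, at the smaller of the two times $t_n$, one of them gives $\vs X_n\ge\eta-\sqrt\kappa>\eta/2$, while the other gives $\vs X_n\le\eta/2$.

\begin{lem}\label{induction}
There is $n_0$ such that the following holds for $n\ge n_0$. Let $u$ be a weak solution with admissible data in which the pairs $n_1,\dots,n$ are at rest. If $u$ has property $\mathcal P_{n+1}(\vs)$, then it has property $\mathcal P_n(-\vs)$.
\end{lem}
\begin{proof}
Otherwise there is a sequence of counterexamples with $n\to\infty$ and $\vs$ fixed. Apply Proposition \ref{averaging}, and extract a further subsequence along which $\gamma_nt_{n+1}\to\tau_1$. Then $\tau_1\le rT=T-T_0$. By \eqref{initial}, the limit satisfies the hypotheses of Proposition \ref{domino}.

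The conclusions of that proposition are the inequalities of $\mathcal P_n(-\vs)$, with a margin which is bounded below on the compact interval $[0,\tau_0]$. By uniform convergence, $\mathcal P_n(-\vs)$ holds with $t_n=\tau_0/\gamma_n$ for large $n$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $(u_0,u_1)$ be the admissible datum with all pairs at rest. For $N$ large, modify only pair $N$, by choosing $(\mathsf a_N,\mathsf b_{N-1})$ to represent the point $P_\vs$ with $\vs=\pm(-1)^N$. The new data differ from $(u_0,u_1)$ by $O(E_N^{1/2})$ in $H^1_0\times L^2$. Let $u^{N,\pm}$ be \emph{any} weak solutions with these data.

By \eqref{initial}, $u^{N,\pm}$ has property $\mathcal P_N(\pm(-1)^N)$, with $t_N=0$. By Lemma \ref{induction} and descending induction, it has property $\mathcal P_n(\pm(-1)^n)$ for all $n_0\le n\le N$.

The energies of the $u^{N,\pm}$ are bounded, and $\partial_t^2u^{N,\pm}$ is bounded in $H^{-1}$. Along a subsequence, $(u^{N,\pm},\partial_tu^{N,\pm})$ therefore converges in $L^2\times H^{-1}$, locally uniformly in time, to some $(u^\pm,\partial_tu^\pm)$. Since $p<6$, the nonlinear terms converge in $L^1$. The data converge strongly, so the energy inequality passes to the limit. Hence $u^+$ and $u^-$ are weak solutions with the same data $(u_0,u_1)$.

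The amplitudes $a_n$ and $b_n$ converge locally uniformly. So $u^\pm$ has property $\mathcal P_n(\pm(-1)^n)$ for every $n\ge n_0$. It follows that $u^+\ne u^-$ on $[0,T/\gamma_n]$ for all such $n$, and $T/\gamma_n\to0$. Since the solutions $u^{N,\pm}$ were arbitrary, no selection of weak solutions can be continuous at $(u_0,u_1)$. This proves (2), and gives one datum as in (1).

It remains to prove density. The weak solutions obtained by approximating $f$ with Lipschitz functions \cite{Sa} propagate at speed at most one. Choosing the $u^{N,\pm}$ in this way, we get solutions $u^\pm$ supported in $\{|x-x_\infty|\le C\ell_{n_1}+t\}$, whose data have norm $O(E_{n_1}^{1/2})$.

Let $(g_0,g_1)\in C_c^\infty(\Omega)^2$. For some $t_*>0$, there is a classical solution $v$ with these data on $[0,t_*]$, compactly supported in $\Omega$. If $t_*$ is small and $n_1$ is large, the supports of $v$ and $u^\pm$ are disjoint on $[0,t_*]$. Then $v+u^\pm$ solve \eqref{NLW} on this interval and satisfy the energy inequality. Continue them after $t_*$ by any weak solutions. We obtain two weak solutions with data $(g_0+u_0,g_1+u_1)$ which differ on every interval $[0,t]$, $t>0$. As $n_1\to\infty$ these data tend to $(g_0,g_1)$, and (1) follows.
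\end{proof}

\begin{thebibliography}{99}
\bibitem{ABC} D. Albritton, E. Bru\'e and M. Colombo. Non-uniqueness of Leray solutions of the forced Navier--Stokes equations. \emph{Ann. of Math.} 196 (2022).
\bibitem{Ar} V. I. Arnold. Instability of dynamical systems with several degrees of freedom. \emph{Soviet Math. Dokl.} 5 (1964).
\bibitem{BSS} M. D. Blair, H. F. Smith and C. D. Sogge. Strichartz estimates for the wave equation on manifolds with boundary. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 26 (2009).
\bibitem{BLP} N. Burq, G. Lebeau and F. Planchon. Global existence for energy critical waves in 3-d domains. \emph{J. Amer. Math. Soc.} 21 (2008).
\bibitem{BP} N. Burq and F. Planchon. Global existence for energy critical waves in 3-d domains: Neumann boundary conditions. \emph{Amer. J. Math.} 131 (2009).
\bibitem{CIP} M. Cadiot, A. D. Ionescu and S. Palasek. Finite-time blow-up for the real-valued defocusing energy-supercritical NLW. arXiv:2610.06678.
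\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao. Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation. \emph{Invent. Math.} 181 (2010).
\bibitem{ELS} J. C. Eilbeck, P. S. Lomdahl and A. C. Scott. The discrete self-trapping equation. \emph{Physica D} 16 (1985).
\bibitem{GV} J. Ginibre and G. Velo. The global Cauchy problem for the non linear Klein--Gordon equation. \emph{Math. Z.} 189 (1985).
\bibitem{IMM} S. Ibrahim, M. Majdoub and N. Masmoudi. Well and ill-posedness issues for energy supercritical waves. arXiv:0906.3092.
\bibitem{JS} H. Jia and V. \v Sver\'ak. Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space? \emph{J. Funct. Anal.} 268 (2015).
\bibitem{LL} D. Lafontaine and C. Laurent. On scattering and profile decomposition for critical nonlinear waves outside weakly trapping obstacles. arXiv:2604.15947.
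\bibitem{Le} G. Lebeau. Perte de r\'egularit\'e pour les \'equations d'ondes sur-critiques. \emph{Bull. Soc. Math. France} 133 (2005).
\bibitem{Li} J.-L. Lions. \emph{Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires}. Dunod, 1969.
\bibitem{MP} N. Masmoudi and F. Planchon. On uniqueness for the critical wave equation. arXiv:math/0603085.
\bibitem{Pa} S. Palasek. Non-uniqueness in the Leray--Hopf class for a dyadic Navier--Stokes model. Preprint, 2024.
\bibitem{PS} Y. Privat and M. Sigalotti. The squares of the Laplacian--Dirichlet eigenfunctions are generically linearly independent. \emph{ESAIM Control Optim. Calc. Var.} 16 (2010).
\bibitem{QZ} P. Qu and M. Zhang. Sharp non-uniqueness of weak solutions to the semilinear wave equation. arXiv:2609.15442.
\bibitem{Ra} Lord Rayleigh. On the passage of waves through apertures in plane screens, and allied problems. \emph{Philos. Mag.} 43 (1897).
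\bibitem{Se} I. E. Segal. The global Cauchy problem for a relativistic scalar field with power interaction. \emph{Bull. Soc. Math. France} 91 (1963).
\bibitem{SWZ} F. Shao, D. Wei and Z. Zhang. On blow-up for the supercritical defocusing nonlinear scalar wave equation. arXiv:2610.19757.
\bibitem{ShSt} J. Shatah and M. Struwe. Well-posedness in the energy space for semilinear wave equations with critical growth. \emph{Internat. Math. Res. Notices} (1994).
\bibitem{SmSo} H. F. Smith and C. D. Sogge. On the critical semilinear wave equation outside convex obstacles. \emph{J. Amer. Math. Soc.} 8 (1995).
\bibitem{Sa} W. A. Strauss. On weak solutions of semi-linear hyperbolic equations. \emph{An. Acad. Brasil. Ci.} 42 (1970).
\bibitem{St} M. Struwe. On uniqueness and stability for supercritical nonlinear wave and Schr\"odinger equations. \emph{Int. Math. Res. Not.} (2006), Art. ID 76737.
\end{thebibliography}
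\end{document}
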